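\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,bm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\p}{\mathbb P}
\newcommand{\e}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\N}{\mathbb N}
\newcommand{\one}{\mathbf 1}
\newcommand{\clt}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\env}{\bm\eta}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\capa}{Cap}
\DeclareMathOperator{\Var}{Var}

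\begin{document}

\title[Sharp speed of random walk on dynamical percolation]{Sharp bounds for the speed of random walk on dynamical percolation in nonamenable transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $v_p(\mu)$ be the speed of random walk on dynamical percolation, with density $p$ and refresh rate $\mu$, in a nonamenable transitive unimodular graph. Gu, Jiang, Peres, Shi, Wu, and Yang bounded the critical speed by $O(\sqrt{\mu\log(1/\mu)})$ and conjectured that the true exponent is $3/4$ on all such graphs. We prove this conjecture, with no logarithmic correction. More generally, we show that
\[
v_p(\mu)\asymp \frac{p\mu}{|p-p_c|+\mu^{1/4}}+(p-p_c)_+^3
\]
uniformly in $p,\mu\in(0,1]$. The proof uses the recent theorem that $p_c<p_{2\to2}$ on these graphs. Its main new ingredient is an entropy inequality that bounds the speed from below by the displacement during a single time interval of length of order $1/\mu$.
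\end{abstract}

\maketitle

\section{Introduction}

Fix an infinite, connected, locally finite, transitive graph $G=(V,E)$ of degree $d$, with graph distance $\dist$ and a root $o$. In \textbf{dynamical percolation} $\env=(\eta_t)_{t\ge0}$, each edge carries a Poisson clock of rate $\mu>0$. Whenever the clock rings, the edge is resampled to be open with probability $p\in(0,1]$. A walker $(X_t)_{t\ge0}$ starts at $o$ and crosses each currently open edge at its position at rate $1/d$. By \cite[Lemma 2.3]{GJ}, the \textbf{speed}
\[
v_p(\mu)=\lim_{t\to\infty}\frac{\dist(X_0,X_t)}{t}
\]
exists almost surely and in $L^1$, and it is a constant that does not depend on $\eta_0$. We therefore always sample $\eta_0$ from the law $\bP_p$ of Bernoulli-$p$ bond percolation. The critical probability of this static model is denoted by $p_c$.

The graph is \textbf{nonamenable} if there is $c>0$ such that at least $c|W|$ edges leave every finite set $W\subset V$. It is \textbf{unimodular} if its automorphism group is unimodular, as is the case for every Cayley graph. On graphs with both properties, Gu, Jiang, Peres, Shi, Wu, and Yang \cite{GJ} proved that, as $\mu\downarrow0$, the speed has order $\mu$ for fixed $p<p_c$ and order $1$ for fixed $p>p_c$. At criticality they obtained
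\begin{equation}\label{eq:old}
c\mu\le v_{p_c}(\mu)\le C\sqrt{\mu\log(1/\mu)},
\end{equation}
where the upper bound assumes the mean-field one-arm estimate. They conjectured \cite[Section 6]{GJ} that the critical speed is of order $\mu^{3/4}$, possibly up to logarithmic factors, on every nonamenable transitive unimodular graph. Our first result confirms this and rules out such factors.

\begin{theorem}[Critical phase]\label{thm:critical}
Let $G$ be a connected, locally finite, nonamenable transitive unimodular graph. There are constants $0<c<C<\infty$, depending only on $G$, such that
\[
c\,\mu^{3/4}\le v_{p_c}(\mu)\le C\mu^{3/4},\qquad\forall\mu\in(0,1].
\]
\end{theorem}

The same arguments give the order of the speed for all values of the two parameters.

\begin{theorem}[All phases]\label{thm:all}
Let $G$ be as in Theorem~\ref{thm:critical}. With constants depending only on $G$,
\begin{equation}\label{eq:main}
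v_p(\mu)\asymp\frac{p\mu}{|p-p_c|+\mu^{1/4}}+(p-p_c)_+^3,\qquad\forall p,\mu\in(0,1],
\end{equation}
and $v_p(\mu)\asymp p$ for all $p\in(0,1]$ and $\mu\ge1$.
\end{theorem}

Thus there is a critical window of width $\mu^{1/4}$. The speed has order $p\mu/(p_c-p)$ below the window and $(p-p_c)^3$ above it. On regular trees, a lower bound with exponent $3$ was predicted in \cite[Section 6]{GJ}, and one with exponent $9$ was proved in \cite[Theorem 4.4]{GJ}.

We use one deep fact about static percolation. Let $T_p(x,y)=\bP_p(x\leftrightarrow y)$, and let $p_{2\to2}$ be the supremum of those $p$ for which $T_p$ is a bounded operator on $\ell^2(V)$. The \textbf{$L^2$ boundedness condition} $p_c<p_{2\to2}$ was introduced by Hutchcroft \cite{H19,H20}, who verified it for several classes of graphs, including nonamenable Gromov hyperbolic ones. A recent preprint of OpenAI \cite{OAI} proves it for all nonamenable quasi-transitive graphs. We need \cite{OAI} only for this statement. Without it, our theorems hold for those $G$ that satisfy $p_c<p_{2\to2}$.

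The main difficulty is the lower bound. Subadditivity turns an upper bound on the displacement at one time into an upper bound on the speed, but gives nothing in the other direction. The next inequality is a substitute. Here $\dist_\omega$ is the graph distance in a subgraph $\omega$.

\begin{proposition}\label{prop:entropy}
Let $G$ be as in Theorem~\ref{thm:critical}, and let $p\in(0,1)$ and $\mu,t>0$. Let $\omega$ be the set of edges that are open at some time in $[0,t]$, and let $q$ be its density. If $\tau:=\|T_q\|_{2\to2}$ is finite, then
\[
\e[\dist_\omega(X_0,X_t)]\le2\tau\log(2\tau)+\tau\log(2d)\Big(\frac2\mu+t\Big)v_p(\mu).
\]
\end{proposition}

We apply this with $t$ a small multiple of $1/\mu$, and count the bridges of $\omega$ that separate $X_0$ from $X_t$. The exponent $3/4$ has a simple heuristic explanation. A critical cluster of radius $r$ has volume $r^2$, and the walk needs time $r^3$ to cross it. The cluster breaks up after time $1/(\mu r)$, so the two times agree when $r=\mu^{-1/4}$. The walker is in such a cluster for a fraction $1/r$ of the time, and there it advances by $r$ in time $r^3$. This suggests the speed $r^{-3}=\mu^{3/4}$.

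\subsection*{Related works}
Dynamical percolation goes back to H\"aggstr\"om, Peres, and Steif \cite{HPS}, and the walk on it to Peres, Stauffer, and Steif \cite{PSS}. For the diffusion constant on $\mathbb Z^d$, $d\ge11$, bounds similar to \eqref{eq:old} were proved in \cite{GJZ}.

The closest result to ours is due to Zuo and Peres \cite{ZP}, who showed that this diffusion constant has the order given in \eqref{eq:main}. Their proof rests on a variational formula for the diffusion constant and on the monotonicity properties that follow from it. We know of no such formula for the speed on a general graph. Two of our steps have counterparts in \cite{ZP}: replacing the walker by a center of its cluster, and joining two large clusters by a short path.

From \cite{GJ} we take the stationarity of the environment seen by the walker, the comparison with the set of edges that are ever open in a time interval, and the lower bound for $p$ far above $p_c$. Our static estimates use methods of Aizenman and Newman \cite{AN}, Nachmias and Peres \cite{NP}, and Kozma and Nachmias \cite{KN}, together with Hutchcroft's volume estimates \cite{H22}.

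\subsection*{Organization}
Section~\ref{sec:prelim} collects facts about the quenched walk and static percolation. Section~\ref{sec:reduction} proves Proposition~\ref{prop:entropy}. Section~\ref{sec:critical} proves Theorem~\ref{thm:critical}. Sections~\ref{sec:super} and~\ref{sec:sub} treat the other two phases and complete the proof of Theorem~\ref{thm:all}. Section~\ref{sec:remarks} discusses the hypotheses and what remains open.

\medskip
\noindent{\bf Notations.} Constants depend only on $G$, and never on $p$ or $\mu$. We write $a\lesssim b$ or $a=O(b)$ if $a\le Cb$ for a constant $C$, and $a\asymp b$ if $a\lesssim b\lesssim a$. We set $\N=\{1,2,\dots\}$ and abbreviate
\[
v:=v_p(\mu),\qquad \rho:=|p-p_c|+\mu^{1/4}.
\]

\section{Preliminaries}\label{sec:prelim}

A configuration is identified with its set of open edges. For $\zeta\subset E$, let $\clt_\zeta(x)$ be the cluster of $x$, let $B_\zeta(x,r)$ be the ball for $\dist_\zeta$, and let $\rad_\zeta(x)=\sup\{\dist_\zeta(x,y):y\in\clt_\zeta(x)\}$. Balls of $G$ are written $B(x,r)$. Define
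\[
\cE_\zeta(f,g)=\sum_{\{x,y\}\in\zeta}(f(x)-f(y))(g(x)-g(y)),\qquad \cE_\zeta(f)=\cE_\zeta(f,f).
\]
The effective conductance from $x$ to infinity is
\[
\capa_\zeta(x)=\inf\{\cE_\zeta(f):f\in\ell^1(V),\ f(x)=1\}.
\]
An edge $e\in\omega$ is a \textbf{bridge} of $\omega$ if its endpoints are not connected in $\omega\setminus e$.

\subsection{The quenched walk and mass transport}
Given $\env$, let $\p^{\env}_x$ be the law of the walk started at $x$, and let $P_{s,t}$ be its transition kernel. The generator at time $s$ is
\[
\cL_sf(x)=\frac1d\sum_{y:\{x,y\}\in\eta_s}(f(y)-f(x)).
\]
It is symmetric, and bounded on $\ell^1(V)$ and $\ell^\infty(V)$. Hence $P_{s,t}$ is doubly stochastic, and $u_s=P_{s,t}u$ solves $-\partial_su_s=\cL_su_s$. Time derivatives are taken almost everywhere, and the functions we differentiate are absolutely continuous. If $f$ is bounded and the increments of $g$ are absolutely summable over $\eta_s$, then
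\begin{equation}\label{eq:parts}
\sum_xf(x)\cL_sg(x)=-\frac1d\cE_{\eta_s}(f,g).
\end{equation}

Unimodularity gives the \textbf{mass-transport principle} \cite[Chapter 8]{LP}: $\sum_xF(o,x)=\sum_xF(x,o)$ for every $F\ge0$ invariant under the diagonal action of the automorphisms. Let $\Phi(x)\ge0$ be an equivariant function of $\env$, and possibly of auxiliary i.i.d.\ labels. Transporting the mass $P_{0,s}(x,y)\Phi(y)$ from $x$ to $y$ gives
\begin{equation}\label{eq:stat}
\e[\Phi(X_s)]=\e[\Phi(o)],\qquad\forall s\ge0.
\end{equation}
In particular, the process seen from the walker is stationary, as in \cite[Lemma 2.5]{GJ}. The mean jump rate is then $p$, so $v\le p$.

For a time interval $J$, put
\[
\omega_J=\bigcup_{s\in J}\eta_s,\qquad\zeta_J=\bigcap_{s\in J}\eta_s.
\]
Both are Bernoulli percolations, with densities that differ from $p$ by at most $p\mu|J|$.

\subsection{Estimates for static percolation}
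Under $\bP_p$ we call the configuration $\zeta$, and we write $\chi(p)=\bE_p|\clt_\zeta(o)|$. We use the following known results.

\begin{theorem}\label{thm:input}
There is a constant $\eps_0>0$, with $q_0:=p_c+2\eps_0<1$, such that the following hold.
\begin{itemize}
\item[(a)] The matrix $T_{q_0}$ is bounded on $\ell^2(V)$.
\item[(b)] For $p<p_c$ and $n\in\N$,
\[
\chi(p)\lesssim(p_c-p)^{-1},\qquad\bP_{p_c}(|\clt_\zeta(o)|\ge n)\lesssim n^{-1/2},\qquad\bE_{p_c}|B_\zeta(o,n)|\asymp n.
\]
\item[(c)] For $p=p_c+\eps$ with $0<\eps\le\eps_0$, there is $\gamma(p)\asymp\eps$ such that
\[
\bE_p|B_\zeta(o,n)|\asymp(n\wedge\eps^{-1})\exp(\gamma(p)n),\qquad\forall n\in\N.
\]
\end{itemize}
\end{theorem}

Part (a) is \cite[Theorem 1.1]{OAI}. It implies the triangle condition $T_{p_c}^3(o,o)<\infty$, which implies (b) by \cite{AN,BA,KN,Sap}; for general transitive graphs see \cite[Section 7]{Hnon} and \cite[Lemma 2.2]{H22}. That (a) implies (c) is \cite[Theorem 1.2]{H22}.

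Following \cite{KN}, let $\Gamma_p(r)$ be the supremum of the probability that $\rad_\zeta(x)\ge r$, over all vertices $x$ and over Bernoulli-$p$ percolations $\zeta$ on subgraphs of $G$. The next lemma is standard, and we recall its proof.

\begin{lemma}\label{lem:static}
If $r\in\N$ and $p\le p_c+2/r$, then
\begin{gather*}
\Gamma_p(r)\lesssim1/r,\qquad\bP_p(|\clt_\zeta(o)|\ge r^2)\lesssim1/r,\qquad\bE_p[|\clt_\zeta(o)|\wedge r^2]\lesssim r,\\
\bE_p|B_\zeta(o,5r)|\lesssim r,\qquad\bE_p[|B_\zeta(o,5r)|^2]\lesssim r^3.
\end{gather*}
If $r\ge2/p_c$ and $p\ge p_c-1/r$, then $\bE_p|B_\zeta(o,r)|\gtrsim r$. If $p\le p_c-1/r$, then
\begin{equation}\label{eq:subtail}
\bE_p[\rad_\zeta(o);\ \rad_\zeta(o)\ge r]\lesssim1.
\end{equation}
\end{lemma}

\begin{proof}
We start with the recursion of \cite{KN}. Suppose that a cluster has radius at least $3r$ and fewer than $ar^2$ vertices. Then there is a first $j\in[r,2r)$ whose intrinsic sphere has fewer than $ar$ vertices. One of them has radius at least $r$ after the ball of radius $j-1$ is deleted, and the remaining edges are unexplored. By Theorem~\ref{thm:input}(b),
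\[
\Gamma_{p_c}(3r)\le C(ar^2)^{-1/2}+ar\,\Gamma_{p_c}(r)^2.
\]
Choose $A\ge1$ with $3C\sqrt{6A}\le A/2$, and take $a=1/(6A)$. Induction gives $\Gamma_{p_c}(3^k)\le A3^{-k}$. For $p<p_c$ we have $\Gamma_p\le\Gamma_{p_c}$, because $p$-percolation is $p_c$-percolation on a random subgraph.

Let $\cA$ be either $\{\rad_\zeta(x)\ge n\}$ or $\{\dist_\zeta(x,y)\le n\}$. This event survives a thinning that keeps one suitable geodesic of length at most $n$. Thus $\bP_{p'}(\cA)\ge(p'/p)^n\bP_p(\cA)$ for $p'\le p$, on any subgraph. This gives the bound on $\Gamma_p$ and both bounds on the mean volume of balls.

Next, $\bP_p(|\clt_\zeta(o)|\ge r^2)\le\Gamma_p(r)+r^{-2}\bE_p|B_\zeta(o,r)|$. The same bound holds for all smaller values of $r$, and summing the tail bounds the truncated mean. The BK inequality, applied at the branch point of two geodesics, gives $\bE_p[|B_\zeta(o,n)|^2]\le(\bE_p|B_\zeta(o,n)|)^3$.

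Finally, exploring up to distance $k$ shows that $\bP_p(\rad_\zeta(o)\ge r+k)$ is at most $\Gamma_p(r)$ times the mean size of the intrinsic sphere of radius $k$. So the left side of \eqref{eq:subtail} is at most $(r+\chi(p))\Gamma_p(r)\lesssim1$.
\end{proof}

\subsection{Bridges between large clusters}
A \textbf{nested pair} $(\zeta,\omega)$ with densities $p\le q$ consists of $\omega\sim\bP_q$ and $\zeta=\omega\cap\xi$, where $\xi\sim\bP_{p/q}$ is independent of $\omega$. For $s\in J\subset J'$, both $(\eta_s,\omega_{J'})$ and $(\zeta_J,\omega_{J'})$ have the law of a nested pair. The BK inequality for $(\omega,\xi)$ applies to edge-disjoint paths, each of which is required to lie in $\zeta$ or in $\omega$.

\begin{proposition}\label{prop:bridges}
There are constants $a\in(0,1)$ and $r_0$ with the following properties. Let $(\zeta,\omega)$ be a nested pair with densities $p\le q\le q_0$.
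\begin{itemize}
\item[(i)] Let $r\ge r_0$ be an integer with $|p-p_c|\le1/r$. Call $e\in\zeta$ \textbf{heavy} if it is a bridge of $\omega$ and $|B_{\zeta\setminus e}(x,2r)|\ge ar^2$ for both endpoints $x$ of $e$. Then
\[
\sum_{e\ni o}\p(e\text{ is heavy})\gtrsim r^{-2}.
\]
\item[(ii)] Let $p=p_c+\eps$ with $0<\eps\le\eps_0$. Call $e\in\zeta$ \textbf{conducting} if it is a bridge of $\omega$ and $\capa_{\zeta\setminus e}(x)\ge a\eps$ for both endpoints $x$ of $e$. Then
\[
\sum_{e\ni o}\p(e\text{ is conducting})\gtrsim\eps^2.
\]
\end{itemize}
\end{proposition}

\begin{proof}
Write $T=T_{q_0}$, and put $\eps=1/r$ in case (i). For a small constant $b>0$, let
\[
\cA_x=\{|B_\zeta(x,r)|\ge br^2\}\ \text{ in case (i)},\qquad\cA_x=\{\capa_\zeta(x)\ge b\eps\}\ \text{ in case (ii)}.
\]
In the first two steps we choose $b$ so that
\begin{equation}\label{eq:onecluster}
\p(\cA_o)\gtrsim\eps,\qquad\p(\cA_x,\ z\in\clt_\omega(x))\lesssim\eps\,T^2(x,z)\quad\forall x,z\in V.
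\end{equation}

\smallskip\noindent\textit{Step 1: one cluster in case (i).}
Let $Z=|B_\zeta(o,r)|$. Lemma~\ref{lem:static} gives $\e Z\asymp r$, $\e Z^2\lesssim r^3$ and $\e[Z;Z<br^2]\lesssim\lceil\sqrt b\,r\rceil$. For small $b$ and large $r$ we get $\e[Z;\cA_o]\gtrsim r$, so $\p(\cA_o)\gtrsim1/r$ by Cauchy--Schwarz.

Suppose that $y\in B_\zeta(x,r)$ and $z\in\clt_\omega(x)$. Follow an $\omega$-path from $z$ until it first meets a $\zeta$-geodesic from $x$ to $y$, at a vertex $w$. This yields $\omega$-paths from $x$ to $w$ and from $w$ to $z$, and a $\zeta$-path of length at most $r$ from $w$ to $y$, all edge-disjoint. Summing the BK bound over $w$ and $y$ gives
\[
br^2\,\p(\cA_x,\ z\in\clt_\omega(x))\le T^2(x,z)\,\e Z,
\]
which proves \eqref{eq:onecluster}.

\smallskip\noindent\textit{Step 2: one cluster in case (ii).}
Let $m=\lceil1/\eps\rceil$. By Lemma~\ref{lem:static}, $\p(|\clt_\zeta(o)|\ge m^2)\lesssim\eps$. On $\cA_x$ there is an infinite simple $\zeta$-path from $x$. The argument of Step 1, applied to this path, gives the second bound in \eqref{eq:onecluster}.

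For the first bound, set $b_k=\e|B_\zeta(o,km)|$. By Theorem~\ref{thm:input}(c), $b_k\asymp m\kappa^k$ for $k\ge1$, where $\log\kappa=\gamma(p)m\asymp1$. Choose a breadth-first spanning tree of $B_\zeta(o,nm)$, and let $\pi_x$ be the set of edges on the tree path from $o$ to $x$. Put
\[
Z_n=|B_\zeta(o,nm)|,\qquad Q_n=\sum_{x,y\in B_\zeta(o,nm)}|\pi_x\cap\pi_y|.
\]
Group the pairs $x,y$ according to the interval $[km,(k+1)m)$ that contains the depth of their last common ancestor. The BK inequality gives
\[
\e[Z_n^2+Q_n/m]\le\sum_{k=0}^n(k+2)\,b_{k+1}b_{n-k}^2\lesssim m\,b_n^2.
\]
For a small constant $c$ and all large $n$,
\[
\e[Z_n;\ Z_n<cmb_n]\le m^2+cmb_n\,\p(|\clt_\zeta(o)|\ge m^2)\le b_n/2.
\]
Hence $\p(Z_n\ge cmb_n)\gtrsim1/m$ by Cauchy--Schwarz. By Markov's inequality, there is a constant $C$ such that $\{Z_n\ge cmb_n,\ Q_n\le Cm^3b_n^2\}$ has probability $\gtrsim\eps$ for all large $n$. So, with probability $\gtrsim\eps$, this event occurs for infinitely many $n$.

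If $f\in\ell^1(V)$ and $f(o)=1$, then summing the increments of $f$ along the paths $\pi_x$ and applying Cauchy--Schwarz gives
\[
Z_n-\|f\|_1\le\sum_{x\in B_\zeta(o,nm)}(f(o)-f(x))\le\sqrt{Q_n\,\cE_\zeta(f)}.
\]
Letting $n\to\infty$ along the values just found gives $\capa_\zeta(o)\ge c^2/(Cm)$. This proves \eqref{eq:onecluster}.

\smallskip\noindent\textit{Step 3: two clusters.}
Take two independent copies $(\zeta^i,\omega^i)$, $i=1,2$. Use the first on the edges touching $\clt_{\omega^1}(o)$ and the second on all other edges. Exploring that cluster shows that the resulting pair has the law of $(\zeta,\omega)$. If $\clt_{\omega^1}(o)$ and $\clt_{\omega^2}(y)$ are disjoint, they are the $\omega$-clusters of $o$ and $y$ in the new pair, and their $\zeta$-edges are unchanged. A union bound over a common vertex $z$ therefore gives
\[
\p(\cA_o,\ \cA_y,\ y\notin\clt_\omega(o))\ge\p(\cA_o)^2-C\eps^2\,T^4(o,y).
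\]
Since $T^4(o,\cdot)\in\ell^2(V)$, we can fix $y$, depending only on $G$, for which the right side is $\gtrsim\eps^2$.

\smallskip\noindent\textit{Step 4: joining the clusters.}
Let $L=\dist(o,y)+1$. Let $S$ be the sphere of radius $L$ about $o$ in $G$, and let $\Lambda$ be the set of edges touching $B(o,L-1)$. On the event of Step 3 there are $x_1\in S\cap\clt_\zeta(o)$ and $x_2\in S\cap\clt_\zeta(y)$ such that, for $i=1,2$,
\begin{equation}\label{eq:exit}
|B_{\zeta\setminus\Lambda}(x_i,r)|\ge\frac{br^2}{2|S|}\ \text{ in case (i)},\qquad\capa_{\zeta\setminus\Lambda}(x_i)\ge\frac{b\eps}{|S|}\ \text{ in case (ii)}.
\end{equation}
In case (i) this follows, for large $r$, by cutting each geodesic after its last edge in $\Lambda$. In case (ii) it follows from the subadditivity of capacity.

So with probability $\gtrsim\eps^2$ there are $x_1,x_2\in S$ that satisfy \eqref{eq:exit} and are not connected in $\omega\setminus\Lambda$. This event does not involve the edges of $\Lambda$. Given it, choose a simple path in $\Lambda$ from $x_1$ to $x_2$, of length at most $2L$, with all inner vertices in $B(o,L-1)$. With conditional probability at least $(p\wedge(1-q))^{|\Lambda|}\gtrsim1$, both $\zeta\cap\Lambda$ and $\omega\cap\Lambda$ equal this path.

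Each edge of the path is then a bridge of $\omega$. The path adds at most $2L$ to distances and to resistances. Its edges are therefore heavy, respectively conducting, for a suitable constant $a$. Since $L$ is a constant, transitivity completes the proof.
\end{proof}

\section{Reduction to a finite time horizon}\label{sec:reduction}

\subsection{A general lower bound}
We need a version of \cite[Proposition 1.5]{GJ} with the correct dependence on $p$. The proof is a spectral comparison in the spirit of Hermon and Sousi \cite{HS}.

\begin{lemma}\label{lem:general}
For all $p\in(0,1]$ and $\mu>0$, we have $v\gtrsim p(\mu\wedge1)$.
\end{lemma}

\begin{proof}
The process $(X_t,\eta_t)$ is reversible for the product of counting measure and $\bP_p$. Write $\|\cdot\|$ for the corresponding $L^2$ norm. The Dirichlet form is
\[
\mathcal D(f)=\frac1d\bE_p\,\cE_\eta(f(\cdot,\eta))+\mu\sum_{x,e}\bE_p\Var_ef(x,\cdot),
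\]
where $\Var_e$ is the variance in the state of $e$. Let $\bar f(x)=\bE_pf(x,\cdot)$. The Efron--Stein inequality gives $\mu\|f-\bar f\|^2\le\mathcal D(f)$. By nonamenability and Cheeger's inequality,
\[
p\|\bar f\|^2\lesssim p\,\cE_E(\bar f)=\bE_p\cE_\eta(\bar f)\le2\bE_p\cE_\eta(f)+4d\|f-\bar f\|^2\lesssim\frac{\mathcal D(f)}{\mu\wedge1}.
\]
Thus $\mathcal D(f)\ge\lambda\|f\|^2$ with $\lambda\asymp p(\mu\wedge1)$. It follows that $\p(X_t\in B(o,k))\le\exp(-\lambda t)|B(o,k)|^{1/2}$, and so $v\ge2\lambda/\log d$.
\end{proof}

\subsection{An entropy inequality: Proof of Proposition~\ref{prop:entropy}}
The idea is that a long open path between two positions of the walker forces these positions to carry information about the environment. Refreshing converts that information into entropy at rate $\mu$, and entropy is bounded by displacement. The argument adapts the classical inequalities between entropy, speed and spectral radius; see \cite[Chapter 14]{LP}.

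\begin{proof}[Proof of Proposition~\ref{prop:entropy}]
Let $X^R$ be the walk that is only allowed to use edges with both endpoints in $B(o,R)$. Together with the states of these edges, it is a finite irreducible Markov chain. Write $\mathsf H$ for Shannon entropy and $\mathsf I$ for mutual information, and put
\[
H(s)=\mathsf H(X^R_s),\qquad I(s)=\mathsf I(X^R_s;\eta_s).
\]
Since $\sum_x(2d)^{-\dist(o,x)}\le2$, Gibbs' inequality gives
\begin{equation}\label{eq:gibbs}
H(s)\le\log2+\log(2d)\,\e[\dist(o,X^R_s)].
\end{equation}

\smallskip\noindent\textit{Step 1: information produces entropy.}
The function $f_s(x,\eta)=\p(X^R_s=x\mid\eta_s=\eta)$ is the density of the finite chain with respect to its reversible measure. It is positive on $B(o,R)$ for $s>0$, and
\[
H(s)-I(s)=\mathsf H(X^R_s\mid\eta_s)=-\sum_x\bE_p[f_s\log f_s].
\]
Differentiate in $s$. The jumps of the walker contribute a nonnegative term. Writing $\mathsf E_e$ for the average over the state of $e$, we obtain
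\begin{align*}
(H-I)'(s)&\ge\mu\sum_{x,e}\bE_p\big[(f_s-\mathsf E_ef_s)\log f_s\big]\\
&\ge\mu\sum_{x,e}\bE_p\Big[f_s\log\frac{f_s}{\mathsf E_ef_s}\Big]
\ge\mu\sum_x\bE_p\Big[f_s\log\frac{f_s}{\bE_pf_s}\Big]=\mu I(s).
\end{align*}
The second inequality is Jensen's, and the third is the subadditivity of entropy for product measures \cite[Theorem 4.10]{BLM}. Since $H(0)=I(0)=0$,
\begin{equation}\label{eq:production}
\mu\int_0^uI(s)\dd s\le H(u),\qquad\forall u\ge0.
\end{equation}

\smallskip\noindent\textit{Step 2: information about a time interval.}
Fix $s\ge0$. Let $J=[s,s+t]$, $\omega=\omega_J$, $Y=X^R_s$ and $Y'=X^R_{s+t}$, and let $\env_J$ be the environment during $J$. Given $\eta_s$, the variables $Y$ and $\env_J$ are independent. Hence
\[
\mathsf I(Y;\omega)\le\mathsf I(Y;\env_J)=I(s).
\]
Given $\env_J$, the law of $Y'$ is the image of the law of $Y$ under a doubly stochastic matrix. Therefore $\mathsf H(Y'\mid\env_J)\ge\mathsf H(Y\mid\env_J)=H(s)-I(s)$, and
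\[
\mathsf I(Y';\omega)\le\mathsf I(Y';\env_J)\le I(s)+H(s+t)-H(s).
\]

\smallskip\noindent\textit{Step 3: long paths carry information.}
Let $\lambda=1/(2\tau)$ and
\[
M(x,y)=\e\big[\exp(\lambda\dist_\omega(x,y));\ y\in\clt_\omega(x)\big].
\]
We bound $M$ as in \cite[Proposition 3.2]{H20}. A geodesic of length $n$ can be cut into $k+1$ consecutive, possibly empty, pieces in $\binom{n+k}k\ge n^k/k!$ ways. So the BK inequality gives
\[
\e[\dist_\omega(x,y)^k/k!;\ y\in\clt_\omega(x)]\le T_q^{k+1}(x,y).
\]
Consequently $\|M\|_{2\to2}\le\sum_{k\ge0}\lambda^k\tau^{k+1}=2\tau$.

Let $\alpha,\beta$ be the laws of $Y,Y'$, and let $\alpha_\omega,\beta_\omega$ be their conditional laws given $\omega$. Clearly $\p(Y=x,Y'=y\mid\omega)\le\sqrt{\alpha_\omega(x)\beta_\omega(y)}$, and the left side vanishes unless $y\in\clt_\omega(x)$. Hence
\[
\e\Bigg[\exp(\lambda\dist_\omega(Y,Y'))\sqrt{\frac{\alpha(Y)\beta(Y')}{\alpha_\omega(Y)\beta_\omega(Y')}}\,\Bigg]\le\sum_{x,y}\sqrt{\alpha(x)}\,M(x,y)\sqrt{\beta(y)}\le2\tau.
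\]
Taking logarithms and using Jensen's inequality and Step 2, we get
\begin{align}
\lambda\,\e[\dist_\omega(Y,Y')]&\le\log(2\tau)+\tfrac12\mathsf I(Y;\omega)+\tfrac12\mathsf I(Y';\omega)\notag\\
&\le\log(2\tau)+I(s)+\tfrac12\big(H(s+t)-H(s)\big).\label{eq:onestep}
\end{align}

\smallskip\noindent\textit{Step 4: averaging over time.}
Integrating \eqref{eq:onestep} and using \eqref{eq:production},
\[
\lambda\int_0^u\e\big[\dist_{\omega_{[s,s+t]}}(X^R_s,X^R_{s+t})\big]\dd s\le u\log(2\tau)+\frac{H(u)}\mu+\frac12\int_u^{u+t}H(s)\dd s.
\]
Insert \eqref{eq:gibbs} and let $R\to\infty$. We may drive all the walks by the same rate-one sequence of attempted jumps. The number of attempts up to time $u+t$ dominates every distance that appears, and $X^R=X$ on $[0,u+t]$ once $R$ exceeds it. So we may replace $X^R$ by $X$. By \eqref{eq:stat}, the integrand on the left then does not depend on $s$. Dividing by $u$ and letting $u\to\infty$ proves the proposition.
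\end{proof}

For the rest of the paper, set
\[
t_0:=\eps_0/\mu,\qquad D:=\dist_{\omega_{[0,t_0]}}(X_0,X_{t_0}).
\]

\begin{corollary}\label{cor:reduction}
If $p_c/2\le p\le p_c+\eps_0$ and $\mu\le1$, then $v\gtrsim\mu\,\e D$.
\end{corollary}

\begin{proof}
The density of $\omega_{[0,t_0]}$ is at most $q_0$. So Proposition~\ref{prop:entropy} and Theorem~\ref{thm:input}(a) give $\mu\,\e D\lesssim\mu+v$. By Lemma~\ref{lem:general}, $\mu\lesssim v$.
\end{proof}

\section{Speed for the critical case}\label{sec:critical}

Theorem~\ref{thm:critical} is the case $p=p_c$ of the following two propositions. Recall that $\rho=|p-p_c|+\mu^{1/4}$.

\begin{proposition}\label{prop:upper}
For all $p,\mu\in(0,1]$, we have $v\lesssim\rho^3$.
\end{proposition}

\begin{proposition}\label{prop:lower}
For all $p,\mu\in(0,1]$, we have $v\gtrsim p\mu/\rho$.
\end{proposition}

\subsection{The upper bound}
Each dyadic scale of small clusters contributes a constant to the mean displacement, which would cost a logarithm. The first lemma shows that this motion can be discarded.

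\begin{lemma}\label{lem:center}
Let $r\in\N$ and $t>0$ satisfy $\mu t\le1/r$ and $p\le p_c+1/r$. Then
\[
tv\lesssim1+\e\big[(\dist(X_0,X_t)-2r)_+\big].
\]
\end{lemma}

\begin{proof}
Give the vertices independent uniform labels, and let $Z_s$ be the vertex of $B_{\eta_s}(X_s,r)$ with the smallest label. Since $\dist(X_s,Z_s)\le r$, the triangle inequality and \eqref{eq:stat} give $tv\le\e[\dist(Z_0,Z_t)]$.

Let $\omega=\omega_{[0,t]}$, whose density $q$ is at most $p_c+2/r$. Let $\Delta$ be the intrinsic diameter of $\clt_\omega(o)$. By Lemma~\ref{lem:static}, $\p(\Delta\ge k)\lesssim1/k$ for $1\le k\le2r$. Hence
\[
\e[\dist(Z_0,Z_t);\ \Delta>r]\le4r\,\p(\Delta>r)+\e\big[(\dist(X_0,X_t)-2r)_+\big],
\]
and the first term on the right is $O(1)$.

On $\{\Delta\le r\}$, let $z$ be the vertex of $\clt_\omega(o)$ with the smallest label. Then $\dist(Z_0,Z_t)\le\Delta$, and $Z_s=z$ whenever $s\le t$ and $z\in B_{\eta_s}(X_s,r)$. By \eqref{eq:stat},
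\[
\e[\dist(Z_0,Z_t);\ \Delta\le r]\le\sum_{s\in\{0,t\}}\e[\Delta;\ \Delta\le r,\ z\notin B_{\eta_s}(o,r)].
\]
Given $\omega$ and the labels, each edge of an $\omega$-geodesic from $o$ to $z$ is missing from $\eta_s$ with probability $1-p/q\le1/r$. So each summand is at most $\e[\Delta^2/r;\ \Delta\le r]\lesssim1$.
\end{proof}

The next lemma is deterministic. It is a time-dependent form of the usual capacity bound for hitting probabilities of reversible chains.

\begin{lemma}\label{lem:hit}
Suppose that $\eta_s\subset\omega$ for all $s\le t$. Let $W\subset N$ be finite sets of vertices, and let $\phi:V\to[0,1]$ equal $1$ on $W$ and $0$ outside $N$. Then
\[
\sum_x\p^{\env}_x(X\text{ visits }W\text{ by time }t)\le2|N|+t\,\cE_\omega(\phi).
\]
\end{lemma}

\begin{proof}
Let $h_s(x)$ be the probability that the walk started from $x$ at time $s$ visits $W$ by time $t$. Then $h_s=1$ on $W$ and $-\partial_sh_s=\cL_sh_s$ outside $W$. Double stochasticity gives $\|h_s\|_1\le(1+t)|W|$. Put
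\[
\Psi(s)=\sum_x\big[(h_s-\phi)^2+2(1-\phi)h_s\big](x).
\]
Since $h_s+1-2\phi$ vanishes on $W$, \eqref{eq:parts} gives
\[
-\Psi'(s)=2\sum_x(h_s+1-2\phi)\cL_sh_s=\frac2d\big(2\cE_{\eta_s}(\phi,h_s)-\cE_{\eta_s}(h_s)\big)\le2\cE_\omega(\phi).
\]
The claim follows because $\Psi(t)\le|N|$ and $\Psi(0)\ge2\sum_{x\notin N}h_0(x)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Let $r=\lfloor1/\rho\rfloor$. Since $v\le1$, we may assume that $r\ge2/p_c$. Put $t=r^3$, so that $\mu t\le1/r$, and let $\omega=\omega_{[0,t]}$. The density $q$ of $\omega$ lies in $[p_c-1/r,\,p_c+2/r]$. Let $n=\lfloor\dist_\omega(X_0,X_t)/(2r)\rfloor$. By Lemma~\ref{lem:center}, it suffices to prove
\begin{equation}\label{eq:goalupper}
r\,\e[n]\lesssim1.
\end{equation}

\smallskip\noindent\textit{Step 1: covering the trajectory by subcritical clusters.}
Using randomness independent of everything else, thin $\omega$ to a percolation $\zeta$ of density $p_c-1/r$. For a cluster $W$ of $\zeta$, let $\diam W$ be its diameter for $\dist_\zeta$, and let
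\[
F(W)=\diam W\cdot\one\{\diam W\ge2r\}.
\]
By \eqref{eq:subtail}, $\e[F(\clt_\zeta(o))]\lesssim1$.

For $1\le k\le n$, let $x_k$ be the first vertex visited by the walk with $\dist_\omega(o,x_k)=2rk$. Given the walk and the environment, the last $2r$ edges of an $\omega$-geodesic from $o$ to $x_k$ all survive the thinning with probability at least $\exp(-12/p_c)$. In that case $\diam\clt_\zeta(x_k)\ge2r$. A cluster $W$ with $\diam W\ge2r$ contains at most $1+\diam W/(2r)\le F(W)/r$ of the points $x_k$. Therefore
\begin{equation}\label{eq:cover}
r\,\e[n]\lesssim\e\sum_{W\text{ visited}}F(W)=\e\bigg[\frac{F(W_o)}{|W_o|}\sum_x\p^{\env}_x(X\text{ visits }W_o\text{ by time }t)\bigg].
\end{equation}
Here $W_o=\clt_\zeta(o)$, and the equality is the mass-transport principle.

\smallskip\noindent\textit{Step 2: the mass that reaches one cluster.}
Let $\cF$ record $W_o$ and the $\zeta$-states of the edges touching it. Given $\cF$, the edges leaving $W_o$ belong to $\omega$ with probability $O(1/r)$ each. The edges not touching $W_o$ form an independent Bernoulli-$q$ percolation. Let $S_j=\{x:\dist_\omega(W_o,x)=j\}$ and $N=\bigcup_{j<2r}S_j$. By Lemma~\ref{lem:static},
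\[
\e[|N|\mid\cF]\le|W_o|+d|W_o|\cdot O(1/r)\cdot O(r)\lesssim|W_o|.
\]

We now use the lanes of \cite{NP}. For $1\le j\le r$, let $L_j$ count the edges of $\omega$ from $S_{j-1}$ to a vertex $y\in S_j$ that is joined to $S_{2r}$ by an $\omega$-path avoiding $S_0\cup\dots\cup S_{j-1}$. These edges form $r$ disjoint cutsets between $W_o$ and $S_{2r}$. By the Nash-Williams inequality and Dirichlet's principle \cite[Chapter 2]{LP}, there is $\phi$ as in Lemma~\ref{lem:hit}, with $W=W_o$, such that
\[
\cE_\omega(\phi)\le\Big(\sum_{j=1}^rL_j^{-1}\Big)^{-1}\le r^{-2}\sum_{j=1}^rL_j.
\]
If $S_{2r}$ is empty, we take $\phi=\one_N$, which has zero energy.

Revealing the edges touching $S_0\cup\dots\cup S_{j-1}$ determines $S_j$. A vertex $y$ as above must have radius at least $r$ in the unrevealed graph. Hence
\[
\e[L_j\mid\cF]\le d\,\Gamma_q(r)\,\e[|S_j|\mid\cF].
\]
Summing over $j$ gives $\e[\cE_\omega(\phi)\mid\cF]\lesssim r^{-3}|W_o|$.

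Since $t=r^3$, Lemma~\ref{lem:hit} shows that the sum over $x$ in \eqref{eq:cover} has conditional mean $O(|W_o|)$. Thus $r\,\e[n]\lesssim\e[F(W_o)]\lesssim1$, which is \eqref{eq:goalupper}.
\end{proof}

\subsection{The lower bound}
Let $\delta\in(0,\eps_0]$ be a small constant, to be fixed in Lemmas~\ref{lem:good} and~\ref{lem:flux}, and put
\[
r=\lfloor\delta/\rho\rfloor.
\]
By Lemma~\ref{lem:general}, we may assume that $r$ exceeds any given constant. Corollary~\ref{cor:reduction} then applies, and our task is to prove that $\e D\gtrsim r$.

Let $\ell=\delta/(\mu r)$. Note that $r\ell\le t_0$ and $\ell\ge r^3/\delta^3$. We call the intervals $[(i-1)\ell,i\ell]$, $1\le i\le r$, \textbf{windows}. Fix a window $J$, and write $\zeta=\zeta_J$ and $\omega=\omega_{[0,t_0]}$. Then $\zeta\subset\omega_J\subset\omega$, and the densities of $\zeta$ and $\omega_J$ are within $2\delta/r$ of $p_c$. Heavy edges are defined by Proposition~\ref{prop:bridges}(i) for the pair $(\zeta,\omega)$.

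Given constants $K\in\N$ and $b>0$, put $k=\lceil br\rceil$. For a cluster $W$ of $\zeta$, let $W^+$ be the cluster of $\omega_J$ that contains it. We call $W$ \textbf{good} if
\begin{itemize}
\item[(G1)] some simple $\zeta$-path in $W$ contains at least $3k$ heavy edges;
\item[(G2)] $|W|\le K^2r^2$, and $W$ has intrinsic diameter at most $2Kr$;
\item[(G3)] $|W^+\setminus W|\le\sqrt\delta\,r^2$.
\end{itemize}

\begin{lemma}\label{lem:good}
There are constants $K,b,c>0$ such that $\p(\clt_\zeta(o)\text{ is good})\ge c/r$ whenever $\delta$ is small enough and $r$ is large enough.
\end{lemma}

\begin{proof}
Let $W=\clt_\zeta(o)$ and $Z=|B_\zeta(o,5r)|$. Let $Y$ count the pairs $(y,e)$ in which $y\in B_\zeta(o,5r)$ and $e$ is a heavy edge separating $o$ from $y$. Every heavy edge separates at least $a^2r^4$ pairs of vertices at $\zeta$-distance at most $5r$. Mass transport and Proposition~\ref{prop:bridges}(i) therefore give $\e Y\gtrsim r^2$.

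We always have $Y\le5rZ$, and $Y\le3kZ$ if (G1) fails. Recall that $\e Z\lesssim r$ and $\e Z^2\lesssim r^3$. For small $b$ and large $r$ it follows that
\[
r^2\lesssim r\,\e[Z;\ \text{(G1)}]\lesssim r^{5/2}\,\p(\text{(G1)})^{1/2}.
\]
So (G1) has probability at least $3c/r$, for a constant $c$ independent of $\delta$.

If $\delta\le1/K$, then Lemma~\ref{lem:static} applies at scale $Kr$. It shows that (G2) fails with probability $O(1/(Kr))$. Fix $K$ so that this is at most $c/r$.

Now condition on $W$ and on the $\zeta$-states of the edges touching it, and suppose that (G2) holds. At most $dK^2r^2$ edges leave $W$, and each lies in $\omega_J$ with probability $O(\delta/r)$. The set $W^+\setminus W$ is the union of the $\omega_J$-clusters in $G\setminus W$ reached through these edges. By Lemma~\ref{lem:static}, the conditional mean of $|W^+\setminus W|\wedge r^2$ is $O(K^2\delta r^2)$. So (G3) fails with conditional probability $O(K^2\sqrt\delta)$.

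Finally, (G1) implies $|W|\ge ar^2$, which has probability $O(1/r)$. Hence the probability that (G1) and (G2) hold and (G3) fails is $O(K^2\sqrt\delta/r)$. This is at most $c/r$ for small $\delta$.
\end{proof}

An ordered pair $(e,e')$ of heavy edges in a good cluster $W$ is \textbf{admissible} if at least $k$ other bridges of $\omega$ separate $e$ from $e'$. We call these its \textbf{inner bridges}. By (G1), a good cluster has at least $k^2$ admissible pairs. For such a pair, let $A$ be the part of $W$ that $e$ cuts off from $e'$, and let $A'$ be the part that $e'$ cuts off from $e$. Both have at least $ar^2$ vertices.

We next arrange that a passage from $A$ to $A'$ cannot be undone. Let $\env^{e,e'}$ be the environment $\env$ with $e$ and $e'$ declared open at all times. We call $(e,e')$ a \textbf{gate} for $J$ if
\begin{itemize}
\item[(1)] $(e,e')$ is admissible in the environment $\env^{e,e'}$;
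\item[(2)] in $\env$, the edge $e$ is closed on $[0,\sigma)$ and open on $[\sigma,t_0]$, for some $\sigma$ in the first third of $J$;
\item[(3)] in $\env$, the edge $e'$ is open on $[0,\sigma')$ and closed on $[\sigma',t_0]$, for some $\sigma'$ in the last third of $J$.
\end{itemize}
The sets $W,W^+,A,A'$ of a gate are those defined from $\env^{e,e'}$. By (2) and (3), the two environments have the same $\omega_J$ and the same $\omega$. We say that the walk, which moves in $\env$, \textbf{passes} the gate if $X_\sigma\in A$ and $X_{\sigma'}\in A'$.

\begin{lemma}\label{lem:flux}
If $\delta$ is small enough, then every gate satisfies
\[
\sum_x\p^{\env}_x(X\text{ passes the gate})\ge\frac{a^2}{4K^2}\,r^2.
\]
\end{lemma}

\begin{proof}
The walk cannot enter or leave $W^+$ during $J$, and $|W^+|\le2K^2r^2$. Let $\beta=|A'|/|W^+|\ge a/(2K^2)$. For $s\in[\sigma,\sigma']$, put
\[
u_s=P_{s,\sigma'}\one_{A'}-\beta\one_{W^+}.
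\]
This function is supported on $W^+$, has sum zero, and satisfies $|u_s|\le1$. By \eqref{eq:parts}, $\partial_s\|u_s\|_2^2=\frac2d\cE_{\eta_s}(u_s)$. Since $\sigma'-\sigma\ge\ell/3$, there is $s\in(\sigma,\sigma')$ with
\[
\cE_{\eta_s}(u_s)\le3dK^2r^2/\ell\le3dK^2\delta^3/r.
\]

At this time all edges of the cluster $W$, including $e$ and $e'$, are open. By (G2) and Cauchy--Schwarz, $(u_s(x)-u_s(y))^2\le2Kr\,\cE_{\eta_s}(u_s)$ for all $x,y\in W$. The mean $\bar u$ of $u_s$ over $W$ satisfies $|W|\bar u^2\le|W||\bar u|\le|W^+\setminus W|$. Hence
\[
\|u_\sigma\|_2^2\le\|u_s\|_2^2\le\sum_{x\in W}(u_s(x)-\bar u)^2+2|W^+\setminus W|\le\big(6dK^5\delta^3+2\sqrt\delta\big)r^2.
\]
For small $\delta$ this is at most $\beta^2|A|/4$. By double stochasticity, the sum in the statement equals
\[
\sum_{y\in A}(\beta+u_\sigma(y))\ge\beta|A|-|A|^{1/2}\|u_\sigma\|_2\ge\beta|A|/2.\qedhere
\]
\end{proof}

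We now fix $\delta$. Let $N_J$ be the number of gates for $J$ that the walk passes.

\begin{lemma}\label{lem:count}
Almost surely, $D\ge k\sum_JN_J$, where the sum is over all windows.
\end{lemma}

\begin{proof}
Fix an $\omega$-geodesic $\pi$ from $X_0$ to $X_{t_0}$. Suppose that the walk passes a gate $(e,e')$ for $J$. Almost surely it does not jump at time $\sigma$. The edge $e$ is a bridge of $\omega$ and is closed before $\sigma$, so the walk stays on the same side of $e$ as $A$ throughout $[0,\sigma]$. Likewise, it stays on the same side of $e'$ as $A'$ throughout $[\sigma',t_0]$. Hence $\pi$ traverses $e$, then all the inner bridges, and then $e'$.

It remains to check that an inner bridge $g$ determines the triple $(J,e,e')$ among those passed by the walk. Up to time $t_0$ the walk crosses $g$ at least once, and only during $(\sigma,\sigma')$. This determines $J$.

The inner bridges are exactly the bridges of $\omega$ on $\pi$ between $e$ and $e'$. They lie on every path from $e$ to $e'$, so they belong to the cluster $W$ and are open throughout $J$. The edges $e$ and $e'$ are not open throughout $J$. Thus $e$ and $e'$ are the nearest bridges of $\omega$ on $\pi$, before and after $g$ respectively, that are not open throughout $J$.
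\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Fix a window $J$. For each gate, let $x$ send the mass $\p^{\env}_x(X\text{ passes the gate})$, spread uniformly over the set $W$ of that gate. The mass-transport principle, Lemma~\ref{lem:flux} and (G2) give
\[
\e N_J\gtrsim\sum_{e,e'}\p\big((e,e')\text{ is a gate for }J,\ o\in W\big).
\]

Each of the conditions (2) and (3) has probability at least
\[
p(1-p)\,\frac{\mu\ell}3\,\exp(-\mu t_0)\gtrsim\frac1r.
\]
They are independent of each other and of $\env^{e,e'}$, which determines condition (1) and the set $W$. Moreover, if $(e,e')$ is admissible in $\env$, then $e,e'\in\zeta$. In that case $\env$ and $\env^{e,e'}$ have the same $(\zeta,\omega_J,\omega)$, so (1) holds with the same cluster $W$. By Lemma~\ref{lem:good},
\[
\e N_J\gtrsim r^{-2}\,\e\big[\#\{\text{admissible pairs in }\clt_\zeta(o)\}\big]\ge r^{-2}k^2\,\frac cr\gtrsim\frac1r.
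\]

There are $r$ windows, so Lemma~\ref{lem:count} gives $\e D\gtrsim k\gtrsim r$. By Corollary~\ref{cor:reduction}, $v\gtrsim\mu r\gtrsim\mu/\rho$.
\end{proof}

\section{Speed for the supercritical case}\label{sec:super}

Above the critical window, Proposition~\ref{prop:upper} gives $v\lesssim(p-p_c)^3$. Here we prove the matching lower bound.

\begin{proposition}\label{prop:super}
For all $p\in(p_c,1]$ and $\mu\in(0,1]$, we have $v\gtrsim(p-p_c)^3$.
\end{proposition}

\begin{proof}
Let $\eps=p-p_c$. Suppose first that $\eps\le\eps_0$, and write $\omega=\omega_{[0,t_0]}$. For a bridge $e=\{x,y\}$ of $\omega$, define
\[
M_e=\sum_z\p^{\env}_z(e\text{ separates }X_0\text{ from }X_{t_0}\text{ in }\omega).
\]
Put $M_e=0$ for all other edges. Since $D$ is at least the number of bridges separating $X_0$ from $X_{t_0}$, mass transport gives
\begin{equation}\label{eq:DM}
\e D\ge\frac12\sum_{e\ni o}\e M_e.
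\end{equation}

Fix a bridge $e=\{x,y\}$. Let $W=\clt_{\omega\setminus e}(y)$, $u_s=P_{s,t_0}\one_W$ and $g_s=u_s-\one_W$. Then $g_{t_0}=0$ and $-\partial_sg_s=\cL_sg_s+\cL_s\one_W$. The last term is supported on $\{x,y\}$, so this equation holds in $\ell^1(V)$. We have $M_e=\|g_0\|_1$ and $u_s(1-u_s)=(1-2\one_W)g_s-g_s^2\le|g_s|$. By \eqref{eq:parts},
\begin{equation}\label{eq:dissipation}
M_e\ge\sum_zu_0(z)(1-u_0(z))=\frac2d\int_0^{t_0}\cE_{\eta_s}(u_s)\dd s.
\end{equation}

Suppose that $e$ is conducting for the nested pair $(\eta_s,\omega)$. The clusters of $x$ and $y$ in $\eta_s\setminus e$ are disjoint, and $u_s-g_s$ is constant on each of them. The definition of capacity gives
\[
\cE_{\eta_s}(u_s)\ge a\eps\,g_s(x)^2+\big(1+g_s(y)-g_s(x)\big)^2+a\eps\,g_s(y)^2\ge a\eps/3.
\]
Combining this with \eqref{eq:DM}, \eqref{eq:dissipation} and Proposition~\ref{prop:bridges}(ii), we get $\e D\gtrsim t_0\eps^3$. Corollary~\ref{cor:reduction} now gives $v\gtrsim\eps^3$.

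For $\eps>\eps_0$ we use \cite[Theorem 1.2]{GJ}, with the explicit constant computed in Sections 4.1 and 4.3 of that paper. Let $p_u$ be the uniqueness threshold and let $p_*\in(p_c,p_u)$. Let $c_*>0$ be the $\bP_{p_*}$-probability that $o$ is a trifurcation point. The bound proved there is
\[
v_p(\mu)\ge\frac{(pc_*)^3}{48\,\mathrm e^2d^3\log d},\qquad\forall p\in(p_*,1].
\]
We may take $p_*=p_c+\eps_0$, because $p_u\ge p_{2\to2}\ge q_0$ (see \cite{H19}). Hence $v\gtrsim1$ in this range.
\end{proof}

\section{Speed for the subcritical case}\label{sec:sub}

Below the critical window, the required lower bound is Proposition~\ref{prop:lower}. It remains to prove the upper bound.

\begin{proposition}\label{prop:sub}
For all $p\in(0,p_c)$ and $\mu>0$, we have $v\lesssim p\mu/(p_c-p)$.
\end{proposition}

\begin{proof}
If $p\ge p_c/2$, take $r=\lceil2/(p_c-p)\rceil$ and $t=1/(\mu r)$. Then $\omega=\omega_{[0,t]}$ has density at most $p_c-1/r$, and $\dist(X_0,X_t)\le\rad_\omega(o)$. Lemma~\ref{lem:center} and \eqref{eq:subtail} give $v\lesssim1/t=\mu r$.

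If $p<p_c/2$, take $t=1/(2\mu)$. Then $\omega_{[0,t]}$ has density $q\le3p/2\le3p_c/4$. By stationarity,
\[
tv\le\e[\dist(X_0,X_t)]\le\chi(q)-1\le dq\,\chi(q)\lesssim p.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
For $\mu\ge1$, combine $v\le p$ with Lemma~\ref{lem:general}. Now let $\mu\le1$. The lower bound in \eqref{eq:main} follows from Propositions~\ref{prop:lower} and~\ref{prop:super}.

If $p\le p_c/2$ or $p\le p_c-\mu^{1/4}$, then $\rho\lesssim p_c-p$, and the upper bound is Proposition~\ref{prop:sub}. Otherwise $p>p_c/2$, and either $\rho\le2\mu^{1/4}$ or $\rho\le2(p-p_c)$. In the first case $\rho^3\lesssim p\mu/\rho$, and in the second $\rho^3\lesssim(p-p_c)^3$. So Proposition~\ref{prop:upper} completes the proof.
\end{proof}

\section{Concluding remarks and questions}\label{sec:remarks}

Our upper bounds use only part (b) of Theorem~\ref{thm:input}. They therefore hold on every transitive unimodular graph that satisfies the triangle condition, whether or not it is amenable.

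The upper bound in \eqref{eq:old} was stated for any transitive unimodular graph with $\bP_{p_c}(\rad_\zeta(o)\ge r)\lesssim1/r$. Under this hypothesis alone we do not reach the exponent $3/4$, but we do get $v_{p_c}(\mu)\lesssim\mu^{2/3}$ for $\mu\le1$. Indeed, the hypothesis and thinning suffice for Lemma~\ref{lem:center} at $p=p_c$. Take $r=\lfloor\mu^{-1/3}\rfloor$ and $t=r^2$. The loop-erasure of the trajectory contains at least $\dist(X_0,X_t)-2r$ vertices from which two edge-disjoint paths of $\omega_{[0,t]}$ reach distance $r$. By the BK inequality, a given vertex has this property with probability $O(r^{-2})$. By mass transport, the walk visits $O((1+t)r^{-2})=O(1)$ such vertices on average, and Lemma~\ref{lem:center} gives the claim.

We have not treated nonunimodular graphs. There \eqref{eq:stat} is not available, and we have no control over the law of the walker's cluster. Steps 1--3 in the proof of Proposition~\ref{prop:entropy} do not use unimodularity, but the estimates of Sections~\ref{sec:critical} and~\ref{sec:super} do. We expect that \eqref{eq:main} remains true.

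Finally, all our estimates are up to constants. Does $\mu^{-3/4}v_{p_c+\lambda\mu^{1/4}}(\mu)$ converge as $\mu\downarrow0$ for each $\lambda\in\mathbb R$? If so, is the limit the same function of $\lambda$ for all $G$, up to a rescaling of the two axes?

\end{document}
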